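\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\quad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\begin{center}\Large\bf Boundary Harnack Inequalities and Uniqueness of the Hardt--Simon Foliation in $\R^9$\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

Each side of an area minimizing hypercone is foliated by the dilates of a smooth area minimizing hypersurface. It is an open problem whether these leaves are the only complete area minimizers on that side. Hardt and Simon proved this for cones with an isolated singularity, and hence for all cones up to $\R^8$.

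We solve the problem in $\R^9$, the first dimension in which a minimizing cone can have non-isolated singularities. No assumption is made on the cone. The main tool is a nonlinear boundary Harnack inequality, in which the singular set serves as the boundary and the gaps between minimizers serve as the positive solutions.

\head{Minimal Foliations} A \emph{minimizer} in an open set $U\subset\R^{n+1}$ is an open set $G\subset U$ that minimizes perimeter under compactly supported variations. We normalize it so that its relative boundary $\p G$ is the support of the perimeter measure. It is \emph{entire} if $U=\R^{n+1}$. A \emph{minimizing cone} is an entire, dilation invariant minimizer $E\neq\emptyset,\R^{n+1}$.

A \emph{leaf} of $E$ is an entire minimizer $P\subset E$ with smooth boundary such that $x\cdot\nu_P>0$ for the inner normal $\nu_P$, and the hypersurfaces $\lambda\,\p P$, $\lambda>0$, foliate $E$. Leaves were constructed for the Simons cone in [BDG], for cones with an isolated singularity in [HS], and for every minimizing cone by Wang [W], cf.\ also [L2].

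We call $E$ \emph{rigid} if every non-empty entire minimizer contained in $E$ is either $E$ or a dilate of one fixed leaf. Besides the cones of [HS], rigidity is known for cylinders over strictly minimizing and strictly stable cones with an isolated singularity. This is the Liouville theorem of Edelen and Sz\'ekelyhidi [ESz], which extends one of Simon [S3]. For the present status of the general problem cf.\ [NNS], Ch.2, and [N].

\head{Statement of Results} Our main result is the following.

\begin{theorem}[\textbf{Uniqueness in $\R^9$}]
Every minimizing cone $E\subset\R^9$ is rigid. Thus, up to dilation, each side of $\p E$ contains exactly one complete area minimizing boundary, and it is a smooth radial graph.
\end{theorem}

Minimizing cones have not been classified even in $\R^8$, and it is not known whether they are all strictly minimizing or strictly stable. So we must allow the cross sections of $E$ along its singular rays to lack both properties.

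To describe what we use instead, let $E_0\subset\R^n$ be a minimizing cone whose boundary is singular exactly at $0$. Let $\lambda_1$ and $\varphi>0$ be the first eigenvalue and eigenfunction of $-\Delta-|A|^2$ on the link of $\p E_0$. Then $r^{-\gamma_\pm}\varphi$ are Jacobi fields on $\p E_0$, where
\[
\gamma_\pm=\frac{n-3}{2}\pm\beta,\qquad \beta=\sqrt{\Big(\frac{n-3}{2}\Big)^2+\lambda_1}\ \ge 0 .
\]

\noindent\textbf{Definition 1}\quad\emph{A minimizing cone $E\subset\R^{n+1}$ is \textbf{admissible} if the singular points of $\p E\setminus\{0\}$ form finitely many rays, and for each such ray $\ell=\R_{>0}\,e$, $|e|=1$,
\[
\rho^{-1}(E-e)\to Z_\ell=E_0\times\R e\quad\mbox{as }\rho\to0 .
\]
Here $E_0\subset e^\perp$ is a cone as above, depending on $\ell$, which satisfies one of
\[
\mathbf{A.}\ \ \beta<1/2,\qquad\qquad \mathbf{B.}\ \ \beta\ge1/2\mbox{ and $\p E_0$ is strictly minimizing.}
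\]}

\begin{theorem}[\textbf{Admissible Cones}]
In every dimension, admissible cones are rigid.
\end{theorem}

Case A includes cross sections that are neither strictly stable nor strictly minimizing. Simons' eigenvalue estimate and its equality case show that all minimizing cones in $\R^9$ are admissible. For arbitrary cones in $\R^{10}$ and beyond we do not solve the problem, cf.\ Remark \ref{limit}.

\head{The Singular Set as a Boundary} Our approach comes from Lohkamp's potential theory on minimal hypersurfaces [L1]. He divides the metric by the square of a curvature scale. This unfolds the regular part into a Gromov hyperbolic space of bounded geometry, with the singular set as its ideal boundary. Coercive linear operators then satisfy boundary Harnack inequalities along the singular set, and the point at infinity of a cone is a single Martin boundary point. Rigidity is the nonlinear counterpart of the last statement.

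The results of [L1] do not apply directly, for two reasons. The Jacobi operator need not be coercive. Also, near the singular set two minimizers need not be graphs over each other, so their difference solves no linear equation. We prove a substitute for the minimizers themselves.

Fix a regular point $p\in\p E$ with $|p|=1$ and inner normal $\nu$. We measure the height of a set $G\subset E$ by $u(G):=\inf\{t\ge0\,|\,p+t\nu\in G\}$. Let $\LL$ be the class of minimizers $G$ in $B_3$ with $\overline G\cap B_3\subset E$.

\begin{theorem}[\textbf{Nonlinear Boundary Harnack Inequality}]
For every admissible cone $E$ there is an $\ve>0$ with the following property. Let $G_1,G_2\in\LL$ satisfy $|(E\setminus G_i)\cap B_3|\le\ve$, and let $H$ be a minimizer in $B_3$ with $G_1\cup G_2\subset H\subset E$. Then
\[
u(G_2)-u(H)<\ve\,\big(u(G_1)-u(H)\big)\quad\Longrightarrow\quad G_1\cap B_1\subset G_2 .
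\]
\end{theorem}

That is, comparing two gaps at one regular point orders the minimizers up to the singular set. We pass this comparison from scale to scale, as De Silva and Savin [DS] do in the linear case. Their argument uses the decay of subsolutions supported near the boundary, which is where coercivity would enter. We obtain this decay from minimality. We cut $G_1\setminus G_2$ across the singular ray, at a place where the gap grows slowly enough that the cut costs almost no area.

\head{Applications} Uniqueness makes the smoothing of a cone canonical.

\begin{theorem}[\textbf{Canonical Smoothings}]
Let $E\subset\R^9$ be a minimizing cone and $P_E$ its leaf with $\dist(0,P_E)=1$.
\begin{enumerate}
\item[(i)] $P_E$ is invariant under every linear isometry that preserves $E$.
\item[(ii)] If minimizing cones $E_j$ converge to $E$, then $\p P_{E_j}\to\p P_E$ smoothly on compact sets.
\item[(iii)] There is an $\ve(E)>0$ such that every $G\in\LL$ with $|(E\setminus G)\cap B_3|\le\ve$ has smooth boundary in $B_2$.
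\end{enumerate}
\end{theorem}

\section{Gaps between Ordered Minimizers}

In this chapter we estimate the gap between two minimizers $G\subset H$. We first do this along Harnack chains in the regular part and then, more sharply, towards a singular ray.

\subsection{Basic Properties of Minimizers}

We use the inequality
\begin{equation}\label{latt}
\Per(K\cup K';\cdot)+\Per(K\cap K';\cdot)\le\Per(K;\cdot)+\Per(K';\cdot)
\end{equation}
and the following classical facts.

\begin{description}
\item[(M1)] Minimizers have perimeter at most $C(n)r^n$ in balls of radius $r$, and their singular sets have dimension at most $n-7$. Any sequence of minimizers subconverges in $L^1_{loc}$ to a minimizer. The boundaries converge locally in Hausdorff distance, and smoothly near regular points of the limit, cf.\ [M].
\item[(M2)] There is an $L_0(n)\ge2$ such that, for a minimizer $G$ in $B_{L_0\rho}(z)$, all regular points of $\p G\cap B_\rho(z)$ lie in one component of the regular part of $\p G$. This follows from the Poincar\'e inequality of [BG].
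\item[(M3)] Two minimizers $G\subset H$ coincide near any common boundary point [S2]. Hence, by (M2), if they are minimizers in $B_{L_0\rho}(z)$ with a common boundary point in $B_\rho(z)$, then $G=H$ in $B_\rho(z)$.
\item[(M4)] If $G$ is entire with smooth boundary, $x\in\p G$, and $v>0$ is superharmonic on $\p G$, then the mean of $v$ over $\p G\cap B_r(x)$ is at most $C(n)$ times its infimum there, [BG], Th.6.
\item[(M5)] If $G_1,G_2$ are minimizers in $B_3$ and $G_1\subset G_2$ near $\p B_1$, then $G_1\cap B_1\subset G_2$.
\end{description}

To see (M5), replace $G_1$ by $G_1\cap G_2$ inside $B_1$. By (\ref{latt}) this gives a minimizer contained in $G_1$ and equal to $G_1$ outside $B_1$. Neither boundary has a compact component, so (M3) shows that the two minimizers agree.

\subsection{Harnack Chains in the Unfolding}

For $x\in\p G$ let $r_G(x)$ be the supremum of all $s$ such that $B_s(x)$ lies in the domain of $G$ and $\p G\cap B_s(x)$ is smooth with $|A|\le1/s$. We set $r_G=0$ at singular points. The function $1/r_G$ plays the role of the skin transform in [L1], and the regular part of $\p G$ with the metric $r_G^{-2}g_{\p G}$ is the unfolding. When $G_j\to G$ and $x_j\to x$, the numbers $r_{G_j}(x_j)$ are eventually bounded below precisely when $x$ is regular.

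\begin{lemma}[\textbf{Local Gap Estimate}]\label{loc}
There are $c_0,C>0$, depending only on $n$, as follows. Let $G,H$ be minimizers in $B_s(x)$, one of which contains the other. Assume that $x\in\p G$, $r_G(x)\ge s$ and $d:=\dist(x,\p H)\le c_0^2s$. Then, in $B_{c_0s}(x)$, $\p H$ is the normal graph over $\p G$ of a function $h$ with
\[
d/C\le|h|\le Cd,\qquad s|\nabla h|+s^2|\nabla^2h|\le Cd .
\]
\end{lemma}

\begin{proof}
Rescale $c_0s$ to $1$ and let $c_0\to0$. Then $G$ subconverges to a half-space, and by (M3) $H$ converges to the same half-space. So for small fixed $c_0$ both boundaries are smooth small graphs in $B_{10c_0s}(x)$. The function $h$ has a sign and solves a linear uniformly elliptic equation. The Harnack inequality and Schauder estimates give the claim.
\end{proof}

For minimizers $G\subset H$ we call $d=d_{G,H}:=\dist(\cdot,\p H)|_{\p G}$ the \emph{gap}. Balls as in \ref{loc} have unit size in the unfolding, and on each of them $\log d$ changes by a bounded amount. We now join points by logarithmically short chains of such balls.

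\begin{proposition}[\textbf{Harnack Inequality for Gaps}]\label{har}
There are $L\ge4L_0^2$ and $N$, depending only on $n$, as follows. Let $G\subset H$ be minimizers in $B_{L\rho}(z)$, let $0<\sigma\le1$, and let $x,y\in\p G\cap B_{8\rho}(z)$ satisfy $r_G(x),r_G(y)\ge\sigma\rho$. Then
\[
d(x)\le L\sigma^{-N}d(y).
\]
\end{proposition}

\begin{proof}
Fix $c>0$. We first show that $d(x)\le C(c,n)\,d(y)$ when $|x-y|\le s$, $r_G(x),r_G(y)\ge cs$, and both sets are minimizers in $B_{4L_0s}(x)$. Otherwise there is a sequence with $s=1$ and $d(x_j)>j\,d(y_j)$. As $d$ is $1$-Lipschitz, $d(y_j)\to0$. The limits of $x_j$ and $y_j$ are regular, and by (M2) they are joined by a regular path. Hence $x_j$ and $y_j$ are joined by paths of bounded length on which $r_{G_j}$ is bounded below. A bounded number of applications of \ref{loc} gives a contradiction.

Next, (M1) gives a $c(n)>0$ such that each ball $B_s(x)$, $s\le2\rho$, contains a point of $\p G$ with $r_G\ge cs$. Choose such points for $s=\sigma\rho,2\sigma\rho,4\sigma\rho,\dots$ until $s\ge\rho$, and do the same for $y$. This joins $x$ to $y$ in at most $C+2\log_2(1/\sigma)$ steps. The first estimate applies to each step, with a constant depending only on $n$.
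\end{proof}

\begin{corollary}[\textbf{Collapsing Gaps}]\label{coll}
Let $G_1^j,G_2^j\subset H^j$ be minimizers in $U$, all converging to the same limit. Let $V$ be a connected open subset of its regular boundary, and let $y_i^j\in\p G_i^j$ converge to points of $V$. Write $d_i^j=d_{G_i^j,H^j}$ and assume that $d_1^j(y_1^j)>0$.
\begin{enumerate}
\item[(i)] $d_1^j/d_1^j(y_1^j)$ subconverges locally uniformly to a positive Jacobi field on $V$.
\item[(ii)] If $d_2^j(y_2^j)/d_1^j(y_1^j)\to0$, then no point of $V$ is an accumulation point of the sets $G_1^j\setminus G_2^j$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \ref{loc}, near compact subsets of $V$ the gap $d_i^j$ is comparable to $d_i^j(y_i^j)$. It equals the graph function up to a factor $1+o(1)$, and the linear equation for that function converges to the Jacobi equation. This gives (i). For (ii), a point of $H^j\setminus G_2^j$ near such a compact set has distance at most $Cd_2^j(y_2^j)$ from $\p H^j$. A point of $G_1^j$ there has distance at least $d_1^j(y_1^j)/C$.
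\end{proof}

\subsection{Growth of Gaps towards $\Sigma$}

From now on $E$ is admissible, $\Sigma$ is the union of $\{0\}$ and the singular rays, and $\delta:=\dist(\cdot,\Sigma)$. We fix a singular ray $\ell$, write $Z=Z_\ell=E_0\times\R e$, and choose a unit vector $\omega\in\p E_0$. On $Z$, $\delta$ denotes the distance to the axis $\R e$.

\head{Blow-Ups} Let $G_j\in\LL$, let $z_j$ stay in a compact subset of $\ell\cap B_3$, and let $\rho_j\to0$. A limit $G_\infty$ of $\rho_j^{-1}(G_j-z_j)$ is an entire minimizer contained in $Z$. By (M3),
\begin{equation}\label{blow}
G_\infty=Z\ \mbox{ or }\ \overline{G_\infty}\subset Z,\quad\mbox{and } G_\infty=Z\mbox{ when }\dist(z_j,G_j)/\rho_j\to0 .
\end{equation}
For $z\in\ell$ we choose a point $x_G(z,\rho)\in\p G$ nearest to $z+\rho\omega$, and set
\[
g_{G,H}(z,\rho):=d_{G,H}\big(x_G(z,\rho)\big).
\]
By (\ref{blow}) there is a $c>0$ such that, for $1/2\le|z|\le2$ and sufficiently small $\rho$ and $\dist(z,G)/\rho$,
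\begin{equation}\label{ref}
x_G(z,\rho)\in B_{2\rho}(z)\quad\mbox{and}\quad r_G\big(x_G(z,\rho)\big)\ge c\rho .
\end{equation}
All smallness conditions below are chosen so that (\ref{ref}) holds.

\begin{definition}[\textbf{Tameness}]
$G\in\LL$ is \textbf{$\kappa$-tame} along $\ell$ if $r_G(x)\ge\kappa\,\delta(x)$ for all $x\in\p G$ with $1/4\le|x|\le5/2$ and $\dist(x,\ell)\le\kappa$. It is $\kappa$-tame if this holds along every singular ray.
\end{definition}

\begin{lemma}\label{tame}
If $Z_\ell$ is rigid, there is a $\kappa>0$ such that every $G\in\LL$ is $\kappa$-tame along $\ell$.
\end{lemma}

\begin{proof}
Otherwise there are $x_j\in\p G_j$ approaching $\ell$ with $r_{G_j}(x_j)/\delta(x_j)\to0$. Blow up at scale $\delta(x_j)$ around the nearest point of $\ell$. The limit is a minimizer in $Z$ with a singular point off the axis. But $Z$ and its leaves have no such point.
\end{proof}

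The next result is the only place where the alternatives A and B are used. It says that at \emph{some} nearby point of the ray, the gap grows more slowly than $\delta^{-(n-2)/2}$.

\begin{proposition}[\textbf{Good Subscales}]\label{good}
There are $\gamma\in(0,\frac{n-2}{2})$, $\tau\in(0,\frac12)$ and $Q\ge8$ as follows. Let $G\in\LL$, $z\in\ell$, $1/2\le|z|\le2$, $\rho\le Q^{-2}$ and $\dist(z,G)\le\rho/Q$. Let $H$ be a minimizer in $B_{Q\rho}(z)$ with $G\subset H\subset E$ in this ball. Then there is a $z'\in\ell$ with $|z'-z|\le\rho$ and
\[
g_{G,H}(z',\tau\rho)\le\tau^{-\gamma}g_{G,H}(z,\rho).
\]
\end{proposition}

\begin{proof}
We translate and rescale so that $z=0$ and $\rho=1$, and write $g=g_{G,H}(0,1)$. If $g=0$, the claim follows from (M3), so let $g>0$. Along any sequence of such configurations with $Q\to\infty$, $G$ and $H$ converge to $Z$. By \ref{coll}, $d/g$ subconverges to a positive Jacobi field $w$ on $\p Z\setminus\R e$ with $w(\omega)=1$.

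We show that there are $\gamma'\in(0,\frac{n-2}{2})$ and $C_*$, independent of the sequence, with
\begin{equation}\label{min}
\min_{|y|\le1/2}w(r\omega+ye)\le C_*r^{-\gamma'}\quad\mbox{for }0<r\le1/4 .
\end{equation}
Then we fix $\gamma\in(\gamma',\frac{n-2}{2})$ and $\tau\le1/4$ with $2C_*\tau^{-\gamma'}\le\tau^{-\gamma}$. A sequence of counterexamples with $Q\to\infty$ would contradict (\ref{min}).

\head{Case A} Here (\ref{min}) holds for every positive Jacobi field with $w(\omega)=1$. Let $\chi(y)=\cos^2(\pi y)$. Then $\chi''\ge-4\pi^2\chi$, and $\chi=\chi'=0$ at $y=\pm1/2$. Integrating over the link of $\p E_0$, we set
\[
I(r):=\int_{-1/2}^{1/2}\int w(r\theta+ye)\,\varphi(\theta)\,\chi(y)\,d\theta\,dy>0 .
\]
The Jacobi equation gives $I''+\frac{n-2}{r}I'-\frac{\lambda_1}{r^2}I\le4\pi^2I$. In the variable $t=-\log r$, the function $J=r^{(n-3)/2}I$ therefore satisfies $J_{tt}\le(\beta^2+4\pi^2e^{-2t})J$.

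Fix $b\in(\beta,1/2)$. For $t$ beyond a fixed $t_0$ we have $(J_t+bJ)_t\le b(J_t+bJ)$. Interior Harnack and gradient estimates bound $J$ and $J_t$ uniformly on $[0,t_0]$. Integrating twice gives $J\le Ce^{bt}$. So $I(r)\le Cr^{-\gamma'}$ with $\gamma'=\frac{n-3}{2}+b$. For some $y$ the integral over the link obeys the same bound, and the Harnack inequality at scale $r$ gives (\ref{min}).

\head{Case B} Now $\p E_0$ is strictly minimizing and strictly stable. Let $P_0$ be a leaf of $E_0$. We use two known facts.

First, a non-zero stationary integral varifold on one side of $\p Z$, whose density at infinity is less than twice that of $\p Z$, is $\p Z$ or a Hardt--Simon leaf times $\R$. This is [ESz], Th.1.1 and the remark after it. By (M3), a non-empty entire minimizer in $Z$ blows down to $Z$. So it is one of the sets $Z_a:=aP_0\times\R e$, $a>0$, or $Z_0:=Z$, and \ref{tame} applies.

Second, outside a compact set $\p P_0$ is the graph over $\p E_0$ of $c\,r^{-\gamma_-}\varphi\cdot(1+O(r^{-\alpha}))$, with $c,\alpha>0$, and $x\cdot\nu_{P_0}\ge c'r^{-\gamma_-}$, cf.\ [HS] and [ESz], Ch.2.

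Put $\gamma'=\frac{n-3}{2}\in(\gamma_-,\gamma_+)$. To prove (\ref{min}) it suffices to show, for all large $Q$, that
\[
\Phi(x):=d(x)\,\delta(x)^{\gamma'}(1-|x|)^N\le Cg\quad\mbox{on }\p G\cap B_1 .
\]
Suppose that $Q_j\to\infty$ and $\Phi_j(x_j)=\max\Phi_j>j\,g_j$. By tameness and \ref{har}, $d_j(x_j)\le C\delta(x_j)^{-N}g_j$. Hence $\delta(x_j)/(1-|x_j|)\to0$. Blow up at scale $\delta(x_j)$ around the nearest point of the axis. In the new scale $d_j(x_j)\le1$, and
\[
d_j\le2^Nd_j(x_j)\,\delta^{-\gamma'}\quad\mbox{on larger and larger balls.}
\]
The limits of $G_j$ and $H_j$ are $Z_a$ and $Z_b$ with $a\ge b\ge0$. If $a>b$, their gap is at least $c\,\delta^{-\gamma_-}$ for large $\delta$. This is impossible since $\gamma_-<\gamma'$.

If $a=b$, then \ref{coll} gives a positive Jacobi field $v\le2^N\delta^{-\gamma'}$ on the regular part of $\p Z_a$. Compare it with $v_0=x\cdot\nu_{Z_a}$ if $a>0$, and with $v_0=(\delta^{-\gamma_-}+\delta^{-\gamma_+})\varphi$ if $a=0$. The quotient $v/v_0$ is bounded. It tends to $0$, uniformly along the axis, as $\delta\to\infty$, and also as $\delta\to0$ when $a=0$. After translating along the axis and passing to a limit, it attains its positive supremum. This contradicts the strong maximum principle.
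\end{proof}

\section{Boundary Harnack Inequalities}

We now compare two minimizers $G_1,G_2$, not assumed to be ordered, inside a common larger minimizer $H$. We write $F:=G_1\setminus G_2$. The aim is to show that $F$ disappears when the gap of $G_2$ is much smaller than that of $G_1$.

\subsection{Exchanging Two Minimizers}

Let $s_i$ be the signed distance to $\p G_i$, negative in $G_i$, and let $\phi:=s_2-s_1$. For a function $\eta$ with values in $[0,1]$ we define
\[
G^+:=\{s_2<\eta\,\phi_+\},\qquad G^-:=\{s_2<\phi-\eta\,\phi_+\}.
\]
Where $\eta=0$ these sets are $G_2$ and $G_1$. Where $\eta=1$ they are $G_1\cup G_2$ and $G_1\cap G_2$. They are monotone in $\eta$, so they always agree with $G_2$ and $G_1$ outside $F$. The cost of the exchange is the signed measure
\[
\mu:=\Per(G^+;\cdot)+\Per(G^-;\cdot)-\Per(G_1;\cdot)-\Per(G_2;\cdot).
\]
It vanishes outside $\overline F$. By (\ref{latt}), $\mu\le0$ on open sets where $\eta\equiv0$ or $\eta\equiv1$.

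\begin{lemma}[\textbf{Quadratic Cost}]\label{ex}
There are $c_1,C>0$, depending only on $n$, as follows. Let $G_1,G_2\subset H$ be minimizers in $B_s(x)$, where $x\in\p G_2$, $r_{G_2}(x)\ge s$ and $d:=d_{G_2,H}(x)\le c_1s$. Let $\eta$ be $(1/s)$-Lipschitz on $B_s(x)$. Then $\Per(G^\pm;B_{c_1s}(x))\le Cs^n$, and for $\zeta\in C^2_c(B_{c_1s}(x))$
\[
\Big|\int\zeta\,d\mu\Big|\le Cd^2s^{n-2}\sum_{i=0}^2s^i\sup|\nabla^i\zeta| .
\]
\end{lemma}

\begin{proof}
Let $s=1$. We may assume that $F$ meets $B_{c_1}(x)$. By \ref{loc}, $\p H$ is a graph over $\p G_2$ in $B_{c_0}(x)$, with $C^2$ norm at most $Cd$. A point of $F\cap B_{c_1}(x)$ lies in $H\setminus G_2$, so it is within $Cd$ of some $x'\in\p H$. The segment from it to $x'$ meets $\p G_1$. For small $c_1$ we can therefore apply \ref{loc} to the pair $H,G_1$ at $x'$. It follows that $\p G_1$ is a graph over $\p G_2$ in $B_{10c_1}(x)$, with $C^2$ norm at most $Cd$. Hence $|\phi|+|\nabla\phi|\le Cd$ in $B_{2c_1}(x)$.

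Let $\psi$ be a Lipschitz function with $|\psi|+|\nabla\psi|\le Cd$. Then $\{s_2<\psi\}$ is the normal subgraph over $\p G_2$ of a function $f$ with $|f|+|\nabla f|\le Cd$ and $|f-\psi|\le Cd^2$ on $\p G_2$. Since $\p G_2$ is minimal, the area element of the graph is $1+O(d^2)$. Thus
\[
\int\zeta\,d\Per(\{s_2<\psi\};\cdot)=\int_{\p G_2}\big(\zeta+\psi\,\nabla\zeta\cdot\nabla s_2\big)+O\big(d^2\|\zeta\|_{C^2}\big).
\]
The sets $G^+,G^-,G_1,G_2$ correspond to $\psi=\eta\phi_+,\ \phi-\eta\phi_+,\ \phi,\ 0$. The integrals on the right therefore cancel in $\mu$.
\end{proof}

\subsection{Descent towards $\Sigma$}

We express the comparison of $G_1$ and $G_2$ at a given scale through an auxiliary minimizer, which may change with the scale. The constant $L$ is that of \ref{har}.

\begin{definition}[\textbf{Envelopes}]
An \textbf{$\ve$-envelope} of $(G_1,G_2)$ at $(z,r)$ is a minimizer $H$ in $B_{Lr}(z)$ such that $G_1\cup G_2\subset H\subset E$ in this ball and
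\[
g_{G_2,H}(z,r)<\ve\,g_{G_1,H}(z,r).
\]
\end{definition}

\begin{proposition}[\textbf{Descent of Envelopes}]\label{desc}
For each $\kappa>0$ there is an $\ve_0>0$ as follows. Let $G_1,G_2\in\LL$, with at least one of them $\kappa$-tame. Let $z\in\ell$, $2/3\le|z|\le3/2$, $0<r,\ve\le\ve_0$, and $\dist(z,G_i)\le\ve_0r$ for $i=1,2$. If there is an $\ve$-envelope at $(z,r)$, then there is one at $(z,r/L)$.
\end{proposition}

\begin{proof}
Suppose there are counterexamples for $\ve_0=1/j$, $j\to\infty$. We drop the index $j$ and pass to subsequences freely. Constants may depend on the sequence but not on $j$. Translate and rescale so that $z=0$ and $r=1$. By (\ref{blow}), $G_1,G_2$ and the given envelope $H$ converge to $Z$ in $B_L$. Set
\[
m:=\ve\,g_{G_1,H}(0,1)>0,\qquad d:=d_{G_2,H},\qquad g:=g_{G_2,H}.
\]
Near compact subsets of $(\p Z\setminus\R e)\cap B_8$, \ref{har} gives
\begin{equation}\label{two}
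d\le Cm,\qquad d_{G_1,H}\ge m/(C\ve).
\end{equation}
By \ref{coll}(ii) there are numbers $\sigma\to0$ with
\begin{equation}\label{thin}
\overline F\cap B_7\subset\{\delta<\sigma\}.
\end{equation}

\head{Step 1: Two Cutting Points} Start at $z_0=3e$ and set $\rho_i=\tau^i/Q$. For large $j$ we have $\dist(z_0,G_2)\le\rho_0/Q$ and $g(z_0,\rho_0)\le Cm$. As long as $\dist(z_i,G_2)\le\rho_i/Q$, Proposition \ref{good} gives a next point $z_{i+1}$, and
\begin{equation}\label{chain}
|z_{i+1}-z_i|\le\rho_i,\qquad g(z_i,\rho_i)\le Cm\rho_i^{-\gamma}.
\end{equation}
Since $\overline{G_2}$ misses the ray, there is a first index $I+1$ with $\dist(z_{I+1},G_2)>\rho_{I+1}/Q$. Put $z^+:=z_I$ and $\rho:=\rho_I$. Then $|z^+-3e|\le1/4$, and $\rho\to0$ because $G_2\to Z$. By the choice of $I$, the limit of $\rho^{-1}(G_2-z^+)$ differs from $Z$. So, by (\ref{blow}),
\begin{equation}\label{off}
\mbox{the closure of }\lim\rho^{-1}(G_2-z^+)\mbox{ misses the axis.}
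\end{equation}
Starting at $-3e$ we obtain a point $z^-$ in the same way.

Let $\eta_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1/4]$ and to $0$ on $[1/4,\infty)$. We set $\eta=0$ outside $B_6$, and in $B_6$
\[
\eta(x):=\eta_0\Big(\frac{(x-z^+)\cdot e}{|x-z^+|}\Big)\cdot\eta_0\Big(-\frac{(x-z^-)\cdot e}{|x-z^-|}\Big).
\]
By (\ref{thin}), $\eta$ is identically $0$ or $1$ near each point of $\overline F\cap B_7$, except on the two walls
\[
W^\pm:=\big\{x\in\overline F\cap B_7\ \big|\ |(x-z^\pm)\cdot e|\le|x-z^\pm|/2\big\}\subset B_{2\sigma}(z^\pm).
\]

\head{Step 2: The Cost of the Cuts} We treat $W^+$. The other wall is identical. For $x\in W^+$ write $s=|x-z^+|$, so that $\delta(x)\ge s/2$. Call $x$ \emph{$\theta$-good} if there is an $x'\in\p G_2$ such that Lemma \ref{ex} applies on $B_{\theta s}(x')$, $|x-x'|\le c_1\theta s/2$, and
\begin{equation}\label{dgood}
d(x')\le Cms^{-\gamma}.
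\end{equation}

We claim that there are fixed $\theta>0$ and $\Lambda>1$ such that all $x\in W^+$ with $s\ge\Lambda\rho$ are $\theta$-good. Indeed, $\dist(z^+,G_2)\le s/\Lambda$. By (\ref{blow}), at scale $s$ around $z^+$ the sets $G_2\subset H\subset E$ are as close to $Z$ as we wish, once $\Lambda$ and $j$ are large. Since $x\in\overline E\setminus G_2$ and $\delta(x)\ge s/2$, a nearest point $x'\in\p G_2$ satisfies $r_{G_2}(x')\ge cs$, with $c$ independent of $\Lambda$. Also $|\nabla\eta|\le C/s$ near $x$. This fixes $\theta$. For large $\Lambda$, the numbers $|x-x'|/s$ and $d(x')/s$ are then as small as required. Finally, choose $i\le I$ with $\rho_i\le s<\rho_{i-1}$. We have $|z_i-z^+|\le2s$, so (\ref{ref}), (\ref{chain}) and \ref{har} give (\ref{dgood}).

For the remaining part of the wall, in $B_{\Lambda\rho}(z^+)$, we distinguish two cases.

\smallskip
\emph{Small gap: $g(z^+,\rho)/\rho\to0$.} Blow up at scale $\rho$ around $z^+$. The limits of $G_2$ and $H$ are entire and have a common boundary point, so they are equal. We may assume that $W^+$ meets $B_{\Lambda\rho}(z^+)$. Any limit of such points lies in the closure of the limit of $G_1$ and outside the limit of $G_2$. By (M3), all three limits are equal and the point lies on their common boundary. This boundary misses the axis by (\ref{off}), and it is smooth because one of $G_1,G_2$ is tame. Hence every $x\in W^+\cap B_{\Lambda\rho}(z^+)$, with nearest point $x'\in\p G_2$, satisfies
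\[
s\ge c\rho,\quad |x-x'|=o(\rho),\quad r_{G_2}(x')\ge c\rho,\quad d(x')\le Cg(z^+,\rho)=o(\rho).
\]
By (\ref{chain}), these points are $\theta'$-good for some fixed $\theta'>0$.

\smallskip
\emph{Large gap: $g(z^+,\rho)\ge c\rho$.} We redefine $\eta$ to be $0$ on $B_{2\Lambda\rho}(z^+)$. The perimeters of $G^\pm$ in $B_{3\Lambda\rho}(z^+)$ are then at most $C\rho^n$. This follows from (M1), the perimeter bound in \ref{ex}, and the area of the sphere $\p B_{2\Lambda\rho}(z^+)$. By (\ref{chain}),
\begin{equation}\label{core}
\rho^n\le Cg(z^+,\rho)^2\rho^{n-2}\le Cm^2\rho^{\,n-2-2\gamma}=o(m^2).
\end{equation}

Now take a smooth Whitney partition of unity $\{\zeta_\alpha\}$ on $\R^{n+1}\setminus\{z^+,z^-\}$. We choose the supports to have diameter a sufficiently small fixed multiple of their distance to $\{z^+,z^-\}$. Then there are boundedly many of them at each dyadic distance.

In the large gap case, the functions whose support meets $\overline{B_{2\Lambda\rho}(z^+)}$ together contribute at most $o(m^2)$ to $\mu$, by (\ref{core}). Among the others, those whose support misses both walls have $\int\zeta_\alpha\,d\mu\le0$. If the support contains a good point at distance $s$ from $z^+$, then \ref{ex} and (\ref{dgood}) give
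\[
\int\zeta_\alpha\,d\mu\le Cm^2s^{\,n-2-2\gamma}.
\]
Since $s\le2\sigma$ and $2\gamma<n-2$, these terms sum to at most $Cm^2\sigma^{n-2-2\gamma}$. Thus $\mu(B_7)\le o(m^2)$.

The sets $G^+,G^-$ agree with $G_2,G_1$ outside $B_4\cap\{\delta<\sigma\}$. The minimality of $G_1$ gives $\Per(G^-;B_7)\ge\Per(G_1;B_7)$, and therefore
\begin{equation}\label{cheap}
\Per(G^+;B_7)\le\Per(G_2;B_7)+o(m^2).
\end{equation}
We also note that $G_2\subset G^+\subset H$ in $B_7$, and
\[
G^+=G_1\cup G_2\quad\mbox{in }\ U:=B_2\cup\big(B_6\cap\{\delta>\sigma\}\big).
\]

\head{Step 3: The New Envelope} Fix a smooth function $\chi\ge0$ with $\chi(3\omega)>0$. We choose its support in a ball around $3\omega$ so small that $s_2$ is smooth there, uniformly for large $j$. Let $K$ minimize
\[
\mathcal F(K):=\Per(K;B_7)+\int_{K\triangle G_2}\chi\,|s_2|
\]
among the sets with $G^+\subset K\subset H$ in $B_7$ and $K=G_2$ outside $B_6$. The integral vanishes for $G^+$, and $\Per(K;B_7)\ge\Per(G_2;B_7)$. So (\ref{cheap}) gives
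\begin{equation}\label{pen}
\int_{K\setminus G_2}\chi\,s_2=o(m^2).
\end{equation}

The obstacles are inactive in $U$. To see this, take a variation of $K$ with compact support in $U$. Within $U$, form its union with $G_2$, then the union with $G_1$, and then the intersection with $H$. By (\ref{latt}) and the minimality of $G_2$, $G_1$ and $H$, none of these operations increases the perimeter. None of them increases the integral, since $G_1\subset G_2\subset H$ on the support of $\chi$. The resulting set satisfies the constraints.

In particular $K$ is a minimizer in $B_2$, and $G_1\cup G_2\subset K\subset E$ there. In all of $U$ it locally minimizes $\Per(K)+\int_K\chi s_2$, and it converges to $Z$. We apply the regularity theory for almost minimizers, [M], Ch.26, and Schauder estimates. Near compact subsets of the connected set $(\p Z\setminus\R e)\cap B_6$, they show that $\p K$ is the normal graph over $\p G_2$ of a function $h\ge0$ which tends to $0$ in $C^2$.

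This graph has mean curvature $-\chi h$, while $\p G_2$ is minimal. So $h$ solves a homogeneous linear uniformly elliptic equation with bounded coefficients. By (\ref{pen}), the minimum of $h$ near $3\omega$ is $o(m)$. The Harnack inequality gives $h=o(m)$ on every compact subset, and hence
\[
g_{G_2,K}(0,1/L)=o(m).
\]
On the other hand, $K$ lies between $G_2$ and $H$. So (\ref{two}) gives
\[
g_{G_1,K}(0,1/L)\ge m/(C\ve)-Cm\ge m/(2C\ve).
\]
For large $j$, the set $K\cap B_1$ is therefore an $\ve$-envelope at $(0,1/L)$. This is a contradiction.
\end{proof}

\subsection{Comparison up to $\Sigma$}

We iterate the descent until we reach the scale at which the minimizers leave the cone.

\begin{proposition}[\textbf{Boundary Harnack Inequality, Tame Case}]\label{bhp}
Theorem 3 holds, with $\ve=\ve(E,p,\kappa)$, when at least one of $G_1,G_2$ is $\kappa$-tame.
\end{proposition}

\begin{proof}
Take counterexamples with $\ve=\ve_j\to0$. Then $G_1^j,G_2^j$ and $H^j$ converge to $E$ in $B_3$. By (M5) there are points $q_j\in G_1^j\setminus G_2^j$ with $3/4\le|q_j|\le5/4$.

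The number $u(G_i^j)-u(H^j)$ is comparable to the gap of $G_i^j$ near $p$, and the regular part of $\p E\cap B_3$ is connected. So \ref{coll}(ii) shows that, along a subsequence, $q_j$ approaches a singular ray $\ell$. Let $z_j\in\ell$ be the nearest point, and set
\[
\rho_j:=\max\{|q_j-z_j|,\ \dist(z_j,G_2^j)\}.
\]
Then $0<\rho_j\to0$ and $\dist(z_j,G_i^j)\le\rho_j$ for $i=1,2$.

Let $\ve_0<1$ be as in \ref{desc}, and fix $r_0\le\min\{\ve_0,1/(8L)\}$. By \ref{loc}, applied along a fixed compact part of the regular set, $H^j$ is a $C\ve_j$-envelope at $(z_j,r_0)$. Let $r_j$ be the smallest of the numbers $r_0L^{-i}$ that is at least $\rho_j/\ve_0$. Repeated use of \ref{desc} gives a $C\ve_j$-envelope $K^j$ at $(z_j,r_j)$.

Blow up at scale $r_j$ around $z_j$. Denote the limits by $G_1,G_2,K$ and $q$. The gap of $G_2^j$ in $K^j$ at the reference point tends to $0$. By (M3), $K=G_2$ in $B_{2L_0}$. Since $q\in\overline{G_1}\setminus G_2$ and $G_1\subset K$, the point $q$ lies on all three boundaries. Hence also $G_1=K$ in $B_{2L_0}$.

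We have $q\perp e$. If $q$ were $0$, then $\rho_j/r_j\to0$, whereas $\rho_j/r_j\ge\ve_0/L$. So $q$ lies off the axis, and by tameness it is a regular point. By (M2) and (\ref{ref}), it lies in the same component of the regular part in $B_{2L_0}$ as the limits of the two reference points. Now \ref{coll}(ii) says that $q$ is not a limit of points of $G_1^j\setminus G_2^j$. This is a contradiction.
\end{proof}

\section{Uniqueness of Minimal Foliations}

In linear potential theory a boundary Harnack inequality implies uniqueness of the Martin function at infinity. Here the dilates of a leaf take the place of the scalar multiples of that function.

\subsection{The Scaling Action}

\begin{proposition}[\textbf{Sliding}]\label{slide}
Let $E$ be admissible, and let $P$ be a leaf such that the sets $\lambda P\cap B_3$, $\lambda>0$, are all $\kappa$-tame for one $\kappa>0$. Then $E$ is rigid.
\end{proposition}

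\begin{proof}
Write $P_\lambda=\lambda P$ for $\lambda>0$ and, in this proof, $P_0=E$. These sets decrease in $\lambda$. For any non-empty entire minimizer $G\subset E$, (M3) shows that $R^{-1}G\to E$ as $R\to\infty$. We put $u_G(R):=R\,u(R^{-1}G)$ and $u_\lambda:=u_{P_\lambda}$.

\head{Spacing of the Leaves} We claim that, for $0\le a<c<b$ and all $R\ge R_0b$,
\begin{equation}\label{space}
\frac{u_c(R)-u_a(R)}{u_b(R)-u_a(R)}\le C\,\frac{c-a}{b-c},
\end{equation}
where $C$ and $R_0$ depend only on $P$ and $p$.

Let $f=u_1$. For large $t$ it is smooth, and $x(t):=tp+f(t)\nu\in\p P$. Since $u_\lambda(R)=\lambda f(R/\lambda)$ tends to $0$ with $\lambda$,
\[
u_\lambda(R)=\int_0^\lambda W(R/s)\,ds,\qquad W(t):=f(t)-tf'(t).
\]
The function $v=x\cdot\nu_P$ is a positive Jacobi field on $\p P$, and hence superharmonic. From $x'(t)\perp\nu_P$ we get $v(x(t))=W(t)\,\nu\cdot\nu_P$, where $\nu\cdot\nu_P\to1$ as $t\to\infty$.

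We have $r_P(x(t))\ge t/C$. So the interior Harnack inequality bounds $v(x(t))$ by a constant times the mean of $v$ over $\p P\cap B_{3t}(x(t))$. By (M4), $W(t)\le CW(t')$ for $R_0\le t'\le t$. Therefore
\[
u_c-u_a\le C(c-a)W(R/c),\qquad u_b-u_c\ge C^{-1}(b-c)W(R/c),
\]
and (\ref{space}) follows.

\head{Comparison} Let $G\neq E$ be a non-empty entire minimizer in $E$. By (M3), $\overline G\subset E$. Set
\[
a:=\sup\{\lambda\ge0\,|\,G\subset P_\lambda\}.
\]
Then $a<\infty$ and $G\subset P_a$. Suppose there is a point $x_0\in P_a\setminus G$, and choose $b>a$ with $x_0\in P_b$.

Let $\ve$ be the constant of \ref{bhp}. For large $R$ we apply that proposition to $(G_1,G_2,H)=R^{-1}(P_b,G,P_a)$. Its conclusion fails at $x_0/R$, so
\[
u_G(R)-u_a(R)\ge\ve\,\big(u_b(R)-u_a(R)\big).
\]
By (\ref{space}) we can choose $c\in(a,b)$, independently of $R$, such that
\[
u_c(R)-u_a(R)<\ve^2\big(u_b(R)-u_a(R)\big)\le\ve\,\big(u_G(R)-u_a(R)\big).
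\]
Now we apply \ref{bhp} to $(G_1,G_2,H)=R^{-1}(G,P_c,P_a)$. It gives $G\cap B_R\subset P_c$ for all large $R$. This contradicts the definition of $a$. Hence $G=P_a$.
\end{proof}

\subsection{Admissible Cones}

\begin{proof}[Proof of Theorems 2 and 3]
We use \ref{slide} twice. First consider a model cylinder $Z_\ell=E_0\times\R e$, which is itself admissible. Let $P_0$ be a leaf of $E_0$. Its boundary is smooth, and its blow-down $\p E_0$ is smooth away from $0$. So $r_{P_0}(x)\ge c|x|$ on $\p P_0$. Thus $P_0\times\R e$ is a leaf of $Z_\ell$ whose dilates are all $\kappa$-tame for one $\kappa$. By \ref{slide}, $Z_\ell$ is rigid.

This holds for each of the finitely many singular rays of $E$. By \ref{tame}, all members of $\LL$ are $\kappa$-tame for one $\kappa$. So \ref{bhp} gives Theorem 3. Applying \ref{slide} to the leaf of $E$ provided by [W] gives Theorem 2.
\end{proof}

\subsection{Cones in $\R^9$}

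\begin{proof}[Proof of Theorem 1]
Let $n=8$. We check that $E$ is admissible. The link of $\p E$ is a $7$-dimensional minimal hypersurface in $S^8$. Its tangent cones are multiplicity one minimizing hypercones in $\R^8$, so they are smooth away from the vertex. Hence the singular points of the link are isolated, and there are finitely many. At each of them the tangent cone $\p E_0$ is unique, by Simon's theorem for multiplicity one cones with an isolated singularity [S1]. This gives the convergence required in Definition 1.

The link of $\p E_0$ is a closed, connected minimal hypersurface of $S^7$ which is not totally geodesic. By Simons [Ss], $\lambda_1\le-6$. By Wu [Wu] and Perdomo [P], equality holds only for the minimal products of two spheres. Consequently
\[
\beta^2=\frac{25}{4}+\lambda_1\le\frac14 .
\]
If the inequality is strict, we are in case A. Otherwise $\p E_0$ is the cone over $S^1\times S^5$, $S^2\times S^4$ or $S^3\times S^3$. The first of these is not minimizing [Sm]. The other two are strictly minimizing, cf.\ [HS] and [ESp], so we are in case B. Theorem 2 applies.
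\end{proof}

\begin{proof}[Proof of Theorem 4]
By Theorem 1, $P_E$ is the only entire minimizer in $E$ at distance $1$ from the origin. This gives (i), and with (M1) it gives (ii).

If (iii) fails, there are $G_j\in\LL$ converging to $E$ with singular points $x_j\in B_2$. Then $0<\delta(x_j)\to0$. If $\delta(x_j)/|x_j|$ stays bounded below, we blow up at scale $|x_j|$ around $0$. Otherwise we blow up at scale $\delta(x_j)$ around the nearest point of $\Sigma$. We obtain an entire minimizer in $E$ with a singular point off $\Sigma$, or one in some $Z_\ell$ with a singular point off the axis. Both contradict Theorem 1.
\end{proof}

\begin{remark}[\textbf{Higher Dimensions}]\label{limit}
Without strict minimality, the only bound we have for the growth of gaps is the exponent $\gamma_+$. The cost of the cut in \ref{desc} is then governed by $n-2-2\gamma_+=1-2\beta$. In $\R^9$ this number is positive except for the quadratic cross sections, where strict minimality is known. In $\R^{10}$, Simons' estimate gives only $\beta\le\sqrt2$ for the cross section of an isolated singular ray, and the singular set may also be two-dimensional. Our argument does not cover all such cones.
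\end{remark}

\end{document}
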